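\documentclass{amsart}

\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=1.35in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{{\bf C}}
\def\M{\mathcal{M}}
\def\W{\mathcal{W}}
\def\tY{\widetilde{Y}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[KPZ scaling for SDDEs]{Kardar--Parisi--Zhang scaling for stochastic delay differential equations with long delay}
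\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{34K50, 60K35, 37H15, 82C24}
\keywords{Stochastic delay differential equation, long delay, KPZ exponents, Lyapunov vector, diffusion constant}

\begin{abstract}
A system with a long delay can be pictured as a one-dimensional medium whose length is the delay. On this basis, the logarithm of its leading Lyapunov vector has been predicted to roughen with the Kardar--Parisi--Zhang (KPZ) exponents. We prove this for the scalar linear stochastic delay differential equation (SDDE) with multiplicative white noise, positive delayed feedback and a stable undelayed part. The result holds for an infinite-dimensional class of nonlinear SDDEs, at fixed noise and fixed nonlinearity. Let $\tau$ denote the delay. Starting from a constant, the mean square width of the solution after $n$ delay intervals is of order $\min(n^{2/3},\tau)$. In the stationary regime, the variance after $n$ round trips is of order $n^{2/3}+n\tau^{-1/2}$. The diffusion constant is of order $\tau^{-3/2}$, in contrast with the order $\tau^{-2}$ given by linear feedback. The proofs combine a pathwise comparison of solutions driven by a common Brownian motion with a time reversal symmetry. They do not use integrability.
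\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}

In lasers with optical feedback and in many control systems, the delay is much longer than every internal time scale. It is then customary to cut the trajectory into pieces whose length is the delay $\tau$, and to regard the $n$th piece as the state at time $n$ of a medium of length $\tau$ \cite{AGLM,GP}. Pikovsky and Politi \cite{PP} proposed that, in this representation, the logarithm of an infinitesimal perturbation of a chaotic delay equation is a growing interface in the Kardar--Parisi--Zhang (KPZ) class. Its width should then grow like $n^{1/3}$ and saturate at $\tau^{1/2}$. S\'anchez, L\'opez, Rodr\'iguez and Mat\'ias \cite{SLRM} argued for a different class, with growth exponent $1/4$. Paz\'o and L\'opez \cite{PL} later found values approaching $1/3$ in simulations with longer delays. The purpose of this work is to determine the exponents rigorously when the fluctuations are modeled by white noise.

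The basic model of this kind is the linear stochastic delay differential equation (SDDE)
\be\label{eq:linear}
dX(t)=\big(\alpha X(t)+\beta X(t-\tau)\big)dt+\sigma X(t)\,dW(t),
\ee
where $W$ is a standard Brownian motion. Its relation to the KPZ class was proposed in \cite{DH}. If $\beta,\sigma>0$ and $X$ is positive, then $Y=\sigma^{-1}\log X$ solves an equation of the form
\be\label{eq:sdde}
Y(t)=Y(0)+\int_0^tf\big(Y(s)-Y(s-\tau)\big)ds+W(t),\qquad t\geq0,
\ee
with an exponential function $f$. We study \eqref{eq:sdde} for every nonincreasing $f$ that changes sign and satisfies a convexity condition (Assumption \ref{ass:f} below). The equation also describes a Brownian particle, or a phase, under delayed difference feedback.

We obtain upper and lower bounds of matching order for three quantities. The first is the width of the solution started from a constant, which is the observable measured in \cite{PL,SLRM} (Theorem \ref{thm:width}). The second is the variance in the stationary regime, before, during and after relaxation (Theorem \ref{thm:variance}). The third is the diffusion constant $D(\tau)=\lim_{t\to\infty}t^{-1}\Var Y(t)$, for which we prove
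$$c\,\tau^{-3/2}\leq D(\tau)\leq C\,\tau^{-3/2}$$
(Theorem \ref{thm:D}). For \eqref{eq:linear}, $\sigma^2D(\tau)$ is the diffusion coefficient of the finite-time Lyapunov exponent. If time is counted in delay intervals, this is the inverse square root law that KPZ scaling predicts for extended chaotic systems \cite{PLP}. Linear feedback $f(z)=-kz$ gives $D(\tau)=(1+k\tau)^{-2}$ instead (see, e.g., \cite{ATK}).

The main difficulty is that the medium is closed, so that information circulates around it indefinitely. We cut its space-time into slanted strips of width $\ell\leq\tau/8$ and height of order $\ell^{3/2}$. On each strip the SDDE coincides with a system of interacting diffusions on the line, driven by the same noise. That system has explicit stationary solutions with any small slope. We show that the maximum of a few of them is a barrier, up to a bounded error. These barriers prevent information from entering through the sides of a strip, and this yields the upper bounds.

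For the lower bound on $D(\tau)$ we use two martingales, one running forward and one backward in time, each with variance $D(\tau)t$. The barriers show that a high plateau in the initial condition spreads over the whole medium in time of order $\tau^{5/2}$. When this happens from a suitably symmetric initial condition, the sum of the two martingales is at least $\tau^{1/2}$. This event has probability bounded away from zero, which gives the bound without a formula for $D(\tau)$.

\subsection{Prior and related work}

The works on long delays cited above are numerical or heuristic. We know of no earlier proof of a KPZ exponent for a delay equation.

On the line, the system of diffusions with exponential $f$ is the polymer of O'Connell and Yor \cite{OY}, whose fluctuation exponent was found by Sepp\"al\"ainen and Valk\'o \cite{SV}. Landon, Noack and Sosoe \cite{LNS} proved that the stationary variance is of order $n^{2/3}$ for a class of non-integrable interactions. Tail bounds are given in \cite{LS}, and a general class of lattice models is treated in \cite{Lattice}. Assumption \ref{ass:f} retains one of the two differential inequalities imposed in \cite{LNS}. Our one-point estimate on the line (Proposition \ref{prop:onepoint}) is a version of these results. We include a short proof because we need it under this weaker hypothesis and uniformly in the slope. As in \cite{LNS}, it rests on an exponential identity that goes back to Rains \cite{Rains} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. We also borrow the reversibility argument of \cite{OY}, the martingale approximation of Gordin \cite{Gordin}, and the idea of comparing increments with those of a tilted stationary solution, as in Cator and Pimentel \cite{CP}.

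For a closed medium of length $L$, Derrida, Evans and Mukamel \cite{DEM} found the order $L^{-1/2}$ of the diffusion constant of the totally asymmetric exclusion process by an exact computation. Baik and Liu \cite{BL} obtained limit laws for that process at the relaxation scale. Dunlap, Gu and Komorowski \cite{DGK} proved the order $L^{-1/2}$ for the KPZ equation on a torus, starting from an explicit formula in terms of Brownian bridges. They deduced the order of the variance after relaxation and in part of the relaxation regime; see also the survey \cite{GK}. These arguments use either exact solvability or the linearity of the stochastic heat equation. Neither is available for \eqref{eq:sdde} with general $f$, and Theorem \ref{thm:variance} covers all regimes.

\subsection{Outline}

Section \ref{sec:delay} introduces the SDDE and the associated spatial system, and Section \ref{sec:main} states the results. The comparison principles and the time reversal symmetry are proved in Section \ref{sec:properties}. Section \ref{sec:line} contains the estimates for the spatial system, and Section \ref{sec:proofs} applies them to the SDDE.

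\subsection{Notation}

Let $\C=C([-\tau,0],\R)$, with supremum norm $\norm{\cdot}$. For a path $Y$ and $t\geq0$, the segment $Y_t\in\C$ is given by $Y_t(r)=Y(t+r)$. We write $\norm{\cdot}_p$ for the $L^p$ norm of a random variable, and $\osc_Ah=\sup_Ah-\inf_Ah$. The letters $c$ and $C$ denote positive constants that depend only on $f$ and may change from line to line. The relation $A\asymp B$ means that $cB\leq A\leq CB$. The probability space is enlarged whenever independent auxiliary variables are needed.

\section{Delay differential equations}\label{sec:delay}

The following condition is in force throughout.

\begin{ass}\label{ass:f}
The function $f\in C^2(\R)$ is nonincreasing and takes both positive and negative values. There is $\kappa>0$ such that $f''\geq\kappa|f'|$.
\end{ass}

\begin{remark}\label{rmk:F}
The inequality says that $F(x)=f(-\kappa^{-1}\log x)$ is convex on $(0,\infty)$. The assumption implies that $f$ is convex and not affine, that $f(z)\to\infty$ as $z\to-\infty$, and that $-\infty<\inf f<0$.
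\end{remark}

\begin{example}\label{ex:linear}
Let $\beta,\sigma>0$ and $\alpha<\sigma^2/2$. The last condition says that \eqref{eq:linear} is almost surely exponentially stable when the delayed term is removed. By It\^o's formula, $X=e^{\sigma Y}$ solves \eqref{eq:linear} if and only if $Y$ solves \eqref{eq:sdde} with
$$f(z)=\sigma^{-1}\big(\alpha-\sigma^2/2+\beta e^{-\sigma z}\big).$$
Assumption \ref{ass:f} holds with $\kappa=\sigma$.
\end{example}

\begin{example}
Assumption \ref{ass:f} holds for finite sums $f(z)=\sum_j\beta_je^{-\sigma_jz}-\gamma$ with positive parameters. More generally, it holds for $f=-V'-\gamma$, where $\gamma>0$ and $V$ is any potential in the class studied in \cite{LNS}.
\end{example}

\subsection{Stochastic delay differential equation}

Given continuous functions $g$ and $w$, the equation
\be\label{eq:onelevel}
dh(r)=f\big(h(r)-g(r)\big)dr+dw(r)
\ee
has a unique global forward solution for each initial value. Indeed, $h-w$ solves an ordinary differential equation whose right side is locally Lipschitz and nonincreasing in the unknown. Solving on successive delay intervals, we obtain for each $\psi\in\C$ a unique pathwise solution $Y^\psi$ of \eqref{eq:sdde} with $Y^\psi_0=\psi$. We write $Y^0$ for the solution with $\psi=0$.

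Let $U(z)=-\int_0^zf(u)du$. This function is convex and grows at least linearly at $\pm\infty$.

\begin{definition}\label{def:stationary}
Let $Z_\tau$ have density proportional to $\exp(-U(z)-z^2/2\tau)$, and let $B^\circ$ be a standard Brownian bridge on $[0,1]$, with $Z_\tau$, $B^\circ$ and $W$ independent. From now on, $Y$ without a superscript denotes the solution of \eqref{eq:sdde} with
\be\label{eq:pi}
Y(r)=\frac{r}{\tau}Z_\tau+\sqrt\tau\,B^\circ(-r/\tau),\qquad r\in[-\tau,0].
\ee
\end{definition}

Each moment of $Z_\tau$ is bounded uniformly in $\tau\geq1$. In particular, the $L^8$ norm of $\norm{Y_0}$ is at most $C\sqrt\tau$.

\begin{prop}\label{prop:stationary}
The process $t\mapsto Y_t-Y(t)$ is stationary. For every $T>0$, the process $t\mapsto-Y(T-\tau-t)$ on $[-\tau,T]$ has increments with the same joint law as those of $Y$.
\end{prop}

Proposition \ref{prop:stationary} is proved in Section \ref{sec:reversal}.

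\subsection{The spatial system}

The function $y(n,r)=Y^\psi(n\tau+r)$ satisfies
\be\label{eq:spatial}
dh(n,r)=f\big(h(n,r)-h(n-1,r)\big)dr+dW_n(r)
\ee
with $W_n=W(n\tau+\cdot)$, wherever $n\tau+r\geq0$. We call \eqref{eq:spatial} the \emph{spatial system} and $n$ the \emph{level}. Adding a constant to a solution gives another solution.

For $a>\inf f$, define a probability measure
$$\nu_a(dz)=e^{-U(z)-az-\Lambda(a)}dz,$$
where $\Lambda(a)$ normalizes it. Its mean is $m(a)=-\Lambda'(a)$ and its variance is $\chi(a)=-m'(a)>0$. Set
$$a_0=\tfrac15|\inf f|,\qquad \mu_a(n,r)=ar+n\,m(a).$$
By Taylor's theorem, for $|a|,|b|\leq4a_0$,
\be\label{eq:taylor}
\big|\mu_b(n,r)-\mu_a(n,r)-(b-a)(r-\chi(a)n)\big|\leq Cn(b-a)^2.
\ee

\begin{lemma}\label{lem:curvature}
We have $\chi'(a)<0$ for all $a>\inf f$.
\end{lemma}

\begin{proof}
Write $m=m(a)$ and $\chi=\chi(a)$, and let $m_3=-\chi'(a)$ be the third central moment of $\nu_a$. The polynomial $q(z)=(z-m)^2-(m_3/\chi)(z-m)-\chi$ has two real zeros and is orthogonal in $L^2(\nu_a)$ to affine functions. Integration by parts gives
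$$\int fq\,d\nu_a=\int(f-a)q\,d\nu_a=-\int q'\,d\nu_a=m_3/\chi.$$
Let $f_0$ be the affine function that agrees with $f$ at the zeros of $q$. Since $f$ is convex and not affine, $(f-f_0)q$ is nonnegative and not identically zero. Hence $m_3>0$.
\end{proof}

We solve \eqref{eq:spatial} on two kinds of domains, both ordered lexicographically.

\begin{definition}\label{def:domains}
The \emph{quadrant} $Q_l$ is $\{0,1,\dots\}\times[l,\infty)$. Its \emph{boundary} consists of the points with $n=0$ or $r=l$. A solution on $Q_l$ satisfies \eqref{eq:spatial} on every level $n\geq1$.

For $\ell\geq\chi(a)$, the \emph{strip} $S(a,x_0,\ell,N)$ is the set of $(n,r)$ with $n\in\{0,\dots,N\}$ and
$$-\ell\leq x\leq\ell+\chi(a),\qquad\text{where }x=r-x_0-\chi(a)n.$$
Its \emph{base} is the part where $n=0$ and $|x|\leq\ell$, its \emph{sides} are the part where $|x|\geq\ell$, and its \emph{core} is the part where $|x|\leq\ell/2$. Its \emph{boundary} is the union of the base and the sides. A solution on the strip satisfies \eqref{eq:spatial} for $n\geq1$ and $|x|\leq\ell$.

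In both cases solutions are continuous in $r$, and they are determined by the noise and their boundary values.
\end{definition}

\begin{remark}\label{rmk:embed}
Suppose $\ell\leq\tau/8$ and $x_0-\ell\geq-\tau$. Then the map $(n,r)\mapsto n\tau+r$ is increasing on $S(a,x_0,\ell,N)$, and it sends the levels $n\geq1$ to disjoint intervals in $[0,\infty)$. Thus $y$ is a solution on the strip, and the noises on its levels are \emph{independent} Brownian motions.
\end{remark}

\begin{notation}
For large $\tau$, let $a_\tau$ be the unique solution of $m(a)=a\tau$. Then $|a_\tau|\leq C/\tau$. We set
$$\chi_\tau=\chi(a_\tau),\qquad t_n=n(\tau+\chi_\tau),\qquad \tY^\psi(t)=Y^\psi(t)-a_\tau t.$$
The time $t_1$ is the duration of one round trip of a disturbance. Note that
\be\label{eq:tilde}
y(n,r)-\mu_{a_\tau}(n,r)=\tY^\psi(n\tau+r).
\ee
\end{notation}

\section{Main results}\label{sec:main}

In the statements below, $\tau_0$ and $n_0$ are sufficiently large constants that depend only on $f$.

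\subsection{The diffusion constant}

\begin{theorem}\label{thm:D}
Suppose Assumption \ref{ass:f} holds and $\tau\geq\tau_0$. The limit
$$D(\tau)=\lim_{t\to\infty}t^{-1}\Var Y^\psi(t)$$
exists and does not depend on $\psi\in\C$. It satisfies $D(\tau)\asymp\tau^{-3/2}$.
\end{theorem}

Theorem \ref{thm:D} is proved in Section \ref{sec:D}.

\subsection{Stationary fluctuations}

\begin{theorem}\label{thm:variance}
Suppose Assumption \ref{ass:f} holds. For all $\tau\geq\tau_0$ and all integers $n\geq n_0$, the solution of Definition \ref{def:stationary} satisfies
$$\Var\big(Y(t_n)-Y(0)\big)\asymp n^{2/3}+n\,\tau^{-1/2}.$$
\end{theorem}

The two terms balance after $\tau^{3/2}$ round trips, that is, at times of order $\tau^{5/2}$. Theorem \ref{thm:variance} is proved in Section \ref{sec:variance}.

\subsection{Growth of the width}

Define the width $\W(t)\geq0$ of the solution started from zero by
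$$\W(t)^2=\frac1\tau\int_{t-\tau}^t\Big(Y^0(s)-\frac1\tau\int_{t-\tau}^tY^0(u)du\Big)^2ds.$$

\begin{theorem}\label{thm:width}
Suppose Assumption \ref{ass:f} holds. For all $\tau\geq\tau_0$ and $t\geq n_0\tau$,
$$E\big[\W(t)^2\big]\asymp\min\big((t/\tau)^{2/3},\tau\big).$$
\end{theorem}

Theorem \ref{thm:width} is proved in Section \ref{sec:width}. Together with Theorem \ref{thm:D} and Example \ref{ex:linear}, it gives the following.

\begin{corollary}
Let $\beta,\sigma>0$ and $\alpha<\sigma^2/2$, and let $X$ solve \eqref{eq:linear} with a positive constant initial condition. For $\tau\geq\tau_0$ and $n\geq n_0$, the mean square width of $\log X$ on the $n$th delay interval is of order $\min(n^{2/3},\tau)$. Moreover, $\lim_{t\to\infty}t^{-1}\Var\log X(t)\asymp\tau^{-3/2}$.
\end{corollary}

\begin{remark}
Thus the growth, roughness and dynamic exponents are $1/3$, $1/2$ and $3/2$. Our results concern white noise models and orders of magnitude. We do not treat coefficients generated by deterministic chaos, and we do not identify limit laws.
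\end{remark}

\section{Properties of solutions}\label{sec:properties}

\subsection{Comparison principles}

\begin{lemma}\label{lem:compare}
Let $h,h^1,\dots,h^k$ be solutions on a quadrant or a strip, driven by the same noise, and let $p$ be a point of the domain. If $h\leq\max_ih^i$ at every boundary point that precedes or equals $p$, then
$$h(p)\leq\max_ih^i(p)+\kappa^{-1}\log k.$$
\end{lemma}

\begin{proof}
Let $G=\kappa^{-1}\log\sum_ie^{\kappa h^i}$ and $w_i=e^{\kappa(h^i-G)}$, and write $\nabla h(n,r)=h(n,r)-h(n-1,r)$. Then $\sum_iw_i=1$ and $\sum_iw_ie^{-\kappa\nabla h^i}=e^{-\kappa\nabla G}$. Where \eqref{eq:spatial} holds, $G(n,\cdot)-W_n$ is continuously differentiable. By Jensen's inequality for the function $F$ of Remark \ref{rmk:F}, its derivative is
$$\sum_iw_if(\nabla h^i)=\sum_iw_iF(e^{-\kappa\nabla h^i})\geq F(e^{-\kappa\nabla G})=f(\nabla G).$$
We show by induction on the level that $h\leq G$ up to the point $p$. This is true at boundary points. Suppose it is true on level $n-1$. At a point of level $n$ where $h>G$, we have $\nabla h>\nabla G$, and so $\partial_r(h-G)\leq f(\nabla h)-f(\nabla G)\leq0$. Since $h\leq G$ at the left end of the level, $h-G$ cannot become positive. Finally, $G\leq\max_ih^i+\kappa^{-1}\log k$.
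\end{proof}

We use only $k\leq3$, and we set $c_\kappa=\kappa^{-1}\log3$. The case $k=1$ shows that the distance between two solutions is at most their largest distance on the boundary. The same argument, applied to \eqref{eq:onelevel} on successive delay intervals, gives
\be\label{eq:contraction}
\min(\psi-\psi')\leq Y^\psi(t)-Y^{\psi'}(t)\leq\max(\psi-\psi'),\qquad\psi,\psi'\in\C,\ t\geq-\tau.
\ee

\begin{lemma}\label{lem:increments}
Let $u$ and $\hat u$ be solutions on $Q_l$ driven by the same noise. Suppose $(\hat u-u)(0,\cdot)$ is nondecreasing and $\nabla\hat u(n,l)\leq\nabla u(n,l)$ for all $n\geq1$. Then $(\hat u-u)(n,\cdot)$ is nondecreasing for all $n$.
\end{lemma}

\begin{proof}
Suppose the claim holds on level $n-1$, and let $\Delta=(\nabla\hat u-\nabla u)(n,\cdot)$. Then
$$d\Delta=\big(f(\nabla\hat u)-f(\nabla u)\big)dr-d(\hat u-u)(n-1,\cdot).$$
Thus $\Delta$ is nonincreasing on any interval where it is positive. Since $\Delta(l)\leq0$, we have $\Delta\leq0$ everywhere. Hence $\partial_r(\hat u-u)=f(\nabla\hat u)-f(\nabla u)\geq0$ on level $n$.
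\end{proof}

\subsection{Time reversal}\label{sec:reversal}

For a path $w$ on $[0,s]$ with $w(0)=0$, let $w^\sharp(r)=w(s)-w(s-r)$. The next lemma is the Burke property of \cite{OY} for general $f$.

\begin{lemma}\label{lem:burke}
Let $a>\inf f$. Let $B$ be a Brownian motion with drift $a$ and let $\zeta$ have law $\nu_a$, with $B$, $\zeta$ and $W$ independent. Let $Z$ solve $dZ=f(Z)dr+dW-dB$ with $Z(0)=\zeta$, and set $\hat B=B+Z-\zeta$. Then, on any interval $[0,s]$,
$$\big(B,Z(0),\hat B,Z(s)\big)\quad\text{has the same law as}\quad\big(\hat B^\sharp,Z(s),B^\sharp,Z(0)\big).$$
In particular, $\hat B$ is a Brownian motion with drift $a$, and $\hat B|_{[0,s]}$ is independent of $Z(s)$.
\end{lemma}

\begin{proof}
The diffusion $Z$ does not explode and has generator $\partial^2+(f-a)\partial$. It is therefore stationary and reversible when started from $\nu_a$. The process $\Sigma=W+B$ is independent of $(W-B,\zeta)$, and hence of $Z$. Moreover,
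$$2B=\Sigma+\int_0^\cdot f(Z)dr-(Z-Z(0)),\qquad 2\hat B=\Sigma+\int_0^\cdot f(Z)dr+(Z-Z(0)).$$
Replacing $(\Sigma,Z)$ by $(\Sigma^\sharp,Z(s-\cdot))$ preserves its law and turns $(B,\hat B)$ into $(\hat B^\sharp,B^\sharp)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stationary}]
Fix $s\in(0,\tau)$. Let $\omega$ be a standard Brownian motion on $[0,\tau]$ and let $\zeta$ have law $\nu_0$, with $\omega$, $\zeta$ and $W$ independent. Set $\gamma=\zeta-\omega(\tau)$. Define $V(r)=\omega(r+\tau)-\omega(\tau)$ on $[-\tau,0]$, and extend $V$ to $[-\tau,s]$ by
$$dV(t)=f\big(\gamma+V(t)-V(t-\tau)\big)dt+dW(t).$$
Lemma \ref{lem:burke} applies with $a=0$, $B=\omega|_{[0,s]}$, $\hat B=V|_{[0,s]}$ and $Z(t)=\gamma+V(t)-V(t-\tau)$. The increments of $V$ on $[-\tau,s]$ are those of $B$, then those of $\omega$ on $[s,\tau]$, and then those of $\hat B$. The middle piece is independent of $(B,\zeta,W)$. Also,
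$$\gamma+\omega(\tau)-\omega(s)=Z(0)-B(s)=Z(s)-\hat B(s).$$
It follows that the joint law of $\gamma$ and the increments of $V$ is unchanged when $V$ is replaced by $t\mapsto-V(s-\tau-t)$.

Given $\gamma$, the law of $\omega$ has density proportional to $e^{-U(\gamma+\omega(\tau))}$ with respect to Wiener measure. For fixed $\omega$ and $W$, the path $V$ depends continuously on $\gamma$. So the conditional law of $V$ is weakly continuous in $\gamma$. It has the reversal symmetry for almost every $\gamma$, and $\gamma$ has a positive density. Hence it has the symmetry at $\gamma=0$, where it is the law of $Y$ on $[-\tau,s]$.

Let $\eta_k=Y_{ks}-Y(ks)$ and $(\Theta\eta)(r)=\eta(-\tau)-\eta(-\tau-r)$. We have shown that $(\eta_0,\eta_1)$ has the law of $(\Theta\eta_1,\Theta\eta_0)$. The law of \eqref{eq:pi} is invariant under the involution $\Theta$, so $\eta_1$ has the law of $\eta_0$. Since $s\in(0,\tau)$ is arbitrary and $Y_t-Y(t)$ is a Markov process, stationarity follows. Now choose $s$ so that $T=Ks$ with $K$ an integer. The Markov chains $(\eta_k)_{k\leq K}$ and $(\Theta\eta_{K-k})_{k\leq K}$ have the same laws of consecutive pairs, and hence the same law. They determine the increments of $Y$ and of its reversal on $[-\tau,T]$.
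\end{proof}

\section{Fluctuations of the spatial system}\label{sec:line}

In this section the noises $W_n$ are independent standard Brownian motions.

\subsection{Stationary solutions}

A \emph{stationary solution of slope $a$} on $Q_l$ is a solution $h$ whose boundary values are as follows. The path $h(0,l+\cdot)-h(0,l)$ is a Brownian motion with drift $a$, and the variables $\nabla h(n,l)$, $n\geq1$, have law $\nu_a$. These are independent of each other and of the noise. In this subsection $l=0$ and $h(0,0)=0$.

\begin{lemma}\label{lem:shift}
If $h$ is a stationary solution of slope $a$ and $(n,r)\in Q_0$, then $h(n+\cdot,r+\cdot)-h(n,r)$ has the same law as $h$. Moreover, $E[h]=\mu_a$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:burke}, $h(1,\cdot)-h(1,0)$ is a Brownian motion with drift $a$. It is independent of the noises and the variables $\nabla h(j,0)$ on the levels $j\geq2$. This gives invariance under shifts of the level. By the same lemma and induction on $j$, the variables $\nabla h(1,r),\dots,\nabla h(j,r)$ have law $\nu_a$, and they are independent of each other and of the increments of $h(j,\cdot)$ on $[0,r]$. They are also independent of the increments of $h(0,\cdot)$ and of the noises after $r$. This gives invariance under shifts of $r$. The formula for the mean follows.
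\end{proof}

\begin{prop}\label{prop:onepoint}
If $h$ is a stationary solution of slope $a$, where $|a|\leq2a_0$, then
$$\norm{(h-\mu_a)(n,\chi(a)n)}_8\leq Cn^{1/3},\qquad n\geq1.$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:shift}, $h(n,r)$ is the sum of a Gaussian variable and $n$ variables of law $\nu_a$. We may therefore assume that $\theta=n^{-1/3}$ is at most $\min(a_0,1/c_\kappa)$.

For $b,b'\in\{a-2\theta,a-\theta,a,a+\theta\}$, construct a solution $h^{b,b'}$ in the same way as $h$, but with drift $b$ on level $0$ and with law $\nu_{b'}$ on the left boundary. Use a common noise, and let solutions with the same $b$, or the same $b'$, share the corresponding part of the boundary. Write $H(b,b')=h^{b,b'}(n,r)$. By Lemma \ref{lem:compare},
\begin{align}
H(a,a)&\leq\max\big(H(a,a+\theta),H(a-\theta,a)\big)+c_\kappa,\label{eq:split1}\\
H(a,a-\theta)&\leq\max\big(H(a,a),H(a-2\theta,a-\theta)\big)+c_\kappa.\label{eq:split2}
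\end{align}

Decompose $H(b,b')$ into the $n$ increments along the left boundary and the increment along level $n$. Since $e^{(b'-b)z}\nu_{b'}(dz)=e^{\Lambda(b)-\Lambda(b')}\nu_b(dz)$, the first part of $e^{(b'-b)H(b,b')}$ changes the law to that of the stationary solution of slope $b$. Under that law, the increment along level $n$ is Gaussian with mean $br$ and variance $r$. Hence
\be\label{eq:EJS}
\log E\big[e^{(b'-b)H(b,b')}\big]=n\big(\Lambda(b)-\Lambda(b')\big)+\frac r2\big(b'^2-b^2\big)=\int_b^{b'}\mu_u(n,r)du.
\ee

Take $r=\chi(a)n+sn^{2/3}$ with $s\geq0$, and set $\xi_s(b,b')=\theta(H(b,b')-\mu_a(n,r))$. Suppose $b'-b=\pm\theta$. Since $n\theta^3=1$, \eqref{eq:EJS} and \eqref{eq:taylor} give
\be\label{eq:EJS2}
\log E\big[e^{\pm\xi_s(b,b')}\big]\leq\frac{s}{2\theta^2}\big((b'-a)^2-(b-a)^2\big)+C.
\ee
With $s=0$, \eqref{eq:split1} and \eqref{eq:EJS2} yield $E[e^{\xi_0(a,a)}]\leq C$, which controls the upper tail.

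Now let $s>2$. By \eqref{eq:EJS2},
$$E\big[e^{-\xi_s(a,a-\theta)}\big]\leq Ce^{s/2},\qquad E\big[e^{\xi_s(a-2\theta,a-\theta)}\big]\leq Ce^{-3s/2}.$$
So, outside an event of probability at most $Ce^{-s/4}$, we have $\xi_s(a,a-\theta)\geq-3s/4$ and $\xi_s(a-2\theta,a-\theta)\leq-5s/4$. Since $\theta c_\kappa\leq1<s/2$, \eqref{eq:split2} then forces $\xi_s(a,a)\geq-3s/4-1$. By Lemma \ref{lem:shift}, $\xi_s(a,a)-\xi_0(a,a)$ is a centered Gaussian variable with variance $s$. Therefore $P(\xi_0(a,a)<-3s)\leq Ce^{-s/4}$. The two tail bounds give $\norm{\xi_0(a,a)}_8\leq C$.
\end{proof}

\subsection{Barriers on a strip}

Suppose independent Brownian noises are given on the levels of a strip $S(a,x_0,\ell,N)$. We extend them by independent increments to a quadrant $Q_l$ with $l\leq x_0-\ell-N\chi(b)$. With independent boundary values, we obtain a stationary solution $g^b$ of slope $b$. Its restriction to the strip is a solution for the given noise.

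\begin{lemma}\label{lem:box}
Let $S=S(a,x_0,\ell,N)$ and $|a|,|b|\leq2a_0$. Suppose $\rho\geq1$, $N\leq\rho^{3/2}$ and $N(b-a)^2\leq600\sqrt\rho$. Then
$$\big\lVert\osc_{S\cap\{|x|\leq\rho\}}\big(g^b-\mu_a-(b-a)x\big)\big\rVert_8\leq C\sqrt\rho.$$
\end{lemma}

\begin{proof}
By \eqref{eq:taylor}, it suffices to bound the oscillation of $g^b-\mu_b$. The hypotheses give $N|b-a|\leq25\rho$. So, on the set in question, $r-\chi(b)n$ lies in an interval $[r_0,r_0+\rho']$ with $r_0\geq l$ and $\rho\leq\rho'\leq C\rho$. Let $\bar g(n,u)=(g^b-\mu_b)(n,r_0+u+\chi(b)n)$, interpolated linearly in $n$. By Lemma \ref{lem:shift} and Proposition \ref{prop:onepoint},
$$\norm{\bar g(n,u)-\bar g(n',u')}_8\leq C\big(|n-n'|^{1/3}+|u-u'|^{1/2}\big).$$
Hence the field $(s,u)\mapsto(\rho')^{-1/2}\bar g((\rho')^{3/2}s,\rho'u)$ on $[0,1]^2$ is H\"older continuous in $L^8$, with exponent $1/3$ and constant $C$. Since $8/3>2$, Kolmogorov's continuity theorem bounds its oscillation in $L^8$ by a constant.
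\end{proof}

The next lemma says that the sides of a strip have little influence on its core.

\begin{lemma}\label{lem:local}
There is a constant $C_1\geq1$ with the following property. Let $R\geq1$, let $\ell$ be sufficiently large depending on $R$, and let $S=S(a,x_0,\ell,N)$ with $|a|\leq a_0$ and $N\leq R^{-2}\ell^{3/2}$. Set $\delta=R\sqrt\ell$. There is an event of probability at least $1-C_1/R$, determined by the noise on $S$ and independent auxiliary variables, on which the following hold for all solutions $h,\hat h$ on $S$, all $A\in\R$ and all points $p$ of the core.
\begin{itemize}
\item[(a)] If $h\leq\mu_a+A$ on the base, and $h\leq\mu_a+A+10\delta$ at the points of the sides that precede $p$, then $h(p)\leq\mu_a(p)+A+3\delta$.
\item[(b)] If $h\geq\mu_a+A$ on the base, then $h(p)\geq\mu_a(p)+A-3\delta$.
\item[(c)] If $h=\hat h$ on the base, and both are within $4\delta$ of $\mu_a+A$ on $S$, then $|h(p)-\hat h(p)|\leq c_\kappa$.
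\end{itemize}
\end{lemma}

\begin{proof}
Let $\theta=24R/\sqrt\ell$, and take $\ell$ so large that $\theta\leq a_0$ and $c_\kappa\leq\delta$. Let $g$ and $g^\pm$ be stationary solutions of slopes $a$ and $a\pm\theta$, normalized to equal $\mu_a$ at $(0,x_0)$. By Lemma \ref{lem:box} with $\rho=2\ell$ and Markov's inequality, the event
$$|g-\mu_a|\leq\delta\quad\text{and}\quad|g^\pm-\mu_a\mp\theta x|\leq\delta\quad\text{on }S$$
has probability at least $1-C_1/R$. On this event, $\max(g^+,g^-)-\mu_a$ is at least $23\delta$ on the sides and at most $13\delta$ on the core.

Let $u$ and $\hat u$ be solutions with $u\leq\hat u$ on the base and $u\leq\mu_a+A'$ at the points of the sides that precede $p$. We apply Lemma \ref{lem:compare} to $u$ and the three solutions $\hat u$ and $g^\pm+A'-23\delta$. This gives
\be\label{eq:local}
u(p)\leq\max\big(\hat u(p),\,\mu_a(p)+A'-10\delta\big)+c_\kappa.
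\ee
For (a), take $u=h$, $\hat u=g+A+\delta$ and $A'=A+10\delta$. For (b), take $u=g+A-\delta$, $\hat u=h$ and $A'=A$. Then $u(p)\geq\mu_a(p)+A-2\delta$, so the maximum in \eqref{eq:local} must equal $h(p)$. For (c), take $A'=A+4\delta$ and let $(u,\hat u)$ be $(h,\hat h)$ and then $(\hat h,h)$. In both cases the maximum equals $\hat u(p)$.
\end{proof}

When this event occurs, we say that the strip is \emph{good}.

\section{Long delay asymptotics}\label{sec:proofs}

Throughout this section $\tau$ is large, and $\ell_0$ denotes a sufficiently large constant. All strips satisfy the conditions of Remark \ref{rmk:embed}, so the results of Section \ref{sec:line} apply to them. We pass between $y$ and $\tY^\psi$ by \eqref{eq:tilde}.

\subsection{Preliminary estimates}

We first bound the solution up to the relaxation time.

\begin{lemma}\label{lem:global}
The $L^8$ norm of $\sup\{|\tY(t)|:-\tau\leq t\leq\tau^{5/2}\}$ is at most $C\sqrt\tau$. The same is true for $\tY^0$.
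\end{lemma}

\begin{proof}
Let $Y^*$ be the solution with initial condition $r\mapsto a_\tau r$, so that $\tY^*=0$ on $[-\tau,0]$. By \eqref{eq:contraction}, it suffices to prove the bound for $\tY^*$. By \eqref{eq:contraction} and Proposition \ref{prop:stationary}, $E[\sup_{[-\tau,2\tau]}|\tY^*|]\leq C\sqrt\tau$.

Let $\ell=\tau/8$, $N=\lfloor R^{-2}\ell^{3/2}\rfloor$ and $\delta=R\sqrt\ell$. Consider the nine strips $S(a_\tau,j\ell,\ell,N)$, $0\leq j\leq8$. The times $n\tau+r$ in their cores cover $[0,N\tau]$. Fix $R$ so large that, with probability at least $1/2$, all nine strips are good and $|\tY^*|\leq\delta$ on $[-\tau,2\tau]$.

On this event, Lemma \ref{lem:local}(b) gives $\tY^*\geq-4\delta$ on $[0,N\tau]$. Suppose that $\tY^*$ first reaches $11\delta$ at a time $t\leq N\tau$. Apply Lemma \ref{lem:local}(a), with $A=\delta$, at a core point that corresponds to $t$. The preceding points of the sides correspond to earlier times, so we obtain $\tY^*(t)\leq4\delta$. This is a contradiction. Hence
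\be\label{eq:half}
P\Big(\sup_{[0,N\tau]}|\tY^*|\geq11\delta\Big)\leq\frac12.
\ee

Let $T$ be a bounded stopping time, and let $\tY^{*,T}$ be the copy of $\tY^*$ driven by $W(T+\cdot)-W(T)$. It is independent of the past at time $T$, and by \eqref{eq:contraction},
\be\label{eq:restart}
|\tY^*(T+t)|\leq\sup_{[T-\tau,T]}|\tY^*|+|\tY^{*,T}(t)|,\qquad t\geq0.
\ee
Take $T$ to be the minimum of $N\tau$ and the first time that $|\tY^*|$ reaches $11k\delta$. By \eqref{eq:half} and induction, $P(\sup_{[0,N\tau]}|\tY^*|\geq11k\delta)\leq2^{-k}$ for all $k$. This proves the bound on $[0,N\tau]$. A bounded number of applications of \eqref{eq:restart}, at multiples of $N\tau$, extends it to $[0,\tau^{5/2}]$.
\end{proof}

We next improve this bound on shorter scales.

\begin{lemma}\label{lem:short}
Let $\ell_0\leq\ell\leq\tau/8$. Then
$$\big\lVert\sup\big\{|\tY(t_n+x)|:0\leq n\leq\ell^{3/2},\ |x|\leq\ell\big\}\big\rVert_2\leq C\sqrt\ell.$$
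The same bound holds for $\tY^0(x_0+t_n+x)$, for each $x_0\in[-\tau/2,\tau/2+\chi_\tau]$.
\end{lemma}

\begin{proof}
In the first case set $x_0=0$. Let $S=S(a_\tau,x_0,\tau/8,\lfloor\ell^{3/2}\rfloor)$, write $\mu=\mu_{a_\tau}$, and let $y$ be the solution on $S$ obtained from $Y$ or $Y^0$. We claim that
\be\label{eq:boundary}
\big\lVert\sup\big\{|y-\mu|:\text{boundary points of }S\text{ with }|x|\leq\rho\big\}\big\rVert_8\leq C\sqrt\rho,\qquad\rho\geq1.
\ee
For $\rho\geq\tau/8$, this follows from Lemma \ref{lem:global}. For smaller $\rho$ only the base is involved. It corresponds to times in $[-\tau,\tau]$, where $|a_\tau t|\leq C$. For $Y$, the claim follows from \eqref{eq:pi} and stationarity. The process $Y^0$ vanishes on $[-\tau,0]$ and solves $dY^0=f(Y^0)dt+dW$ on $[0,\tau]$. Its distance to the stationary solution of this diffusion equation, whose density is proportional to $e^{-2U}$, does not increase. So $\norm{Y^0(t)}_8\leq C$ on $[0,\tau]$. The drift points toward a zero $z_*$ of $f$, and therefore
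$$\sup_{[t,t']}|Y^0-z_*|\leq|Y^0(t)-z_*|+\osc_{[t,t']}W,\qquad 0\leq t\leq t'\leq\tau.$$
This proves \eqref{eq:boundary}.

Let $\theta=\ell^{-1/2}$. Let $g$ and $g^\pm$ be stationary solutions of slopes $a_\tau$ and $a_\tau\pm\theta$ that equal $\mu$ at $(0,x_0)$. For $s\geq1$, set $q=(s\sqrt\ell+\theta|x|)/4$. Let $\mathcal E_s$ be the event that $|g-\mu|\leq q$ and $|g^\pm-\mu\mp\theta x|\leq q$ on $S$, and that $|y-\mu|\leq q$ on the boundary of $S$. Put $\rho_k=2^ks\ell$. We have $q\geq2^ks\sqrt\ell/8$ when $k=0$, and also when $|x|\geq\rho_k/2$. By Lemma \ref{lem:box}, \eqref{eq:boundary} and Markov's inequality,
\be\label{eq:Es}
P(\mathcal E_s^c)\leq C\sum_{k\geq0}\frac{\rho_k^4}{(2^ks\sqrt\ell)^8}\leq Cs^{-4}.
\ee

Suppose $\mathcal E_s$ occurs, and write $G=\max(g^+,g^-)$. Then $|G-\mu-\theta|x||\leq q$. On the boundary, $y-G\leq2q-\theta|x|\leq s\sqrt\ell/2$. By Lemma \ref{lem:compare}, $y\leq G+s\sqrt\ell/2+c_\kappa$ on $S$. Thus $y-\mu\leq Cs\sqrt\ell$ where $|x|\leq\ell$.

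For the lower bound, consider a boundary point. If $\theta|x|\geq7s\sqrt\ell$, then $G-g\geq\theta|x|-2q\geq3s\sqrt\ell$. Otherwise $g-y\leq2q\leq4s\sqrt\ell$. By Lemma \ref{lem:compare},
$$g\leq\max\big(y+4s\sqrt\ell,\ G-3s\sqrt\ell\big)+c_\kappa\quad\text{on }S.$$
Where $|x|\leq\ell$, we have $G-g\leq\sqrt\ell+2q\leq2s\sqrt\ell$. Since $c_\kappa<\sqrt\ell$, the maximum there is attained by its first entry, and so $y-\mu\geq-Cs\sqrt\ell$. The lemma now follows from \eqref{eq:Es}.
\end{proof}

The last estimate shows that a plateau spreads.

\begin{lemma}\label{lem:spread}
Let $R_1=18C_1$, $\ell_0\leq\ell\leq\tau/8$ and $N=\lfloor R_1^{-2}\ell^{3/2}\rfloor$. There is an event of probability at least $1/2$, independent of $Y_0$, on which
$$\min_{[t_N-8\ell,\,t_N]}\tY\geq\min_{[-3\ell,-\ell]}\tY-C\sqrt\ell.$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:curvature}, for $j=0,\dots,8$ there is a slope $b_j$ with
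$$\chi(b_j)N=\chi_\tau N+(2-j)\ell,\qquad|b_j-a_\tau|\leq C\ell/N\leq C\ell^{-1/2}.$$
Each strip $S(b_j,-2\ell,\ell,N)$ has base $[-3\ell,-\ell]$. The top level of its core corresponds to the times within $\ell/2$ of $t_N-j\ell$. By \eqref{eq:taylor}, $|\mu_{b_j}-\mu_{a_\tau}|\leq C\sqrt\ell$ on the strip. With probability at least $1/2$, all nine strips are good for $R=R_1$. This event is determined by $W$ and auxiliary variables. On it, the claim follows from Lemma \ref{lem:local}(b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}\label{sec:D}

\subsubsection*{Martingale approximation}
By Proposition \ref{prop:stationary}, $E[Y(t)]=vt$ for some constant $v=v(\tau)$. For $\psi\in\C$, let $\Gamma_t(\psi)=E[Y^\psi(t)]-vt$. By \eqref{eq:contraction}, $\Gamma_t$ is $1$-Lipschitz and commutes with the addition of constants. Since $E[\Gamma_t(Y_0)]=0$, we have $|\Gamma_t(0)|\leq E\norm{Y_0}$. Using \eqref{eq:contraction} again,
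\be\label{eq:Gamma}
\min\psi-C\sqrt\tau\leq\Gamma_t(\psi)\leq\max\psi+C\sqrt\tau.
\ee
The averages $t^{-1}\int_0^t\Gamma_u\,du$ are equicontinuous and pointwise bounded on the separable space $\C$. So they converge pointwise, along some sequence $t\to\infty$, to a function $\Gamma$. This function is $1$-Lipschitz, commutes with the addition of constants, and satisfies \eqref{eq:Gamma}.

The Markov property gives $E[\Gamma_u(Y_s^\psi)]=\Gamma_{u+s}(\psi)+vs$. By dominated convergence, $E[\Gamma(Y_s^\psi)]=\Gamma(\psi)+vs$. Hence
$$\M(t)=\Gamma(Y_t)-\Gamma(Y_0)-vt$$
is a square integrable martingale with stationary increments. In particular, $E[\M(t)^2]=Dt$ for some $D\geq0$. By \eqref{eq:Gamma} and stationarity, $\norm{Y(t)-vt-\M(t)}_2\leq C\sqrt\tau$. Therefore
\be\label{eq:approx}
\big|\sqrt{\Var Y(t)}-\sqrt{Dt}\big|\leq C\sqrt\tau,\qquad t\geq0.
\ee
Together with \eqref{eq:contraction}, this shows that $t^{-1}\Var Y^\psi(t)\to D$ for every $\psi\in\C$.

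\subsubsection*{Upper bound}
Let $N_*=\lfloor R_1^{-2}(\tau/8)^{3/2}\rfloor$ and $T=t_{N_*}$. Then $c\tau^{5/2}\leq T\leq\tau^{5/2}$. By Lemma \ref{lem:global},
\be\label{eq:atT}
\Var Y(T)\leq C\tau,\qquad|v-a_\tau|\,T=|E[\tY(T)]|\leq C\sqrt\tau.
\ee
By \eqref{eq:approx}, $DT\leq C\tau$. Thus $D\leq C\tau^{-3/2}$.

\subsubsection*{Lower bound}
Define an isometry $J$ of $\C$ by $(J\psi)(r)=-\psi(-\tau-r)$. The reversed process in Proposition \ref{prop:stationary} has segment $JY_T$ at time $0$ and segment $JY_0$ at time $T$. Since $\M(T)$ depends only on the increments of $Y$, the variable
$$\widehat\M=\Gamma(JY_0)-\Gamma(JY_T)-vT$$
has the same law as $\M(T)$. By \eqref{eq:Gamma} and the Lipschitz property,
\be\label{eq:sum}
\M(T)+\widehat\M\geq2(\min Y_T-vT)-\norm{JY_0-Y_0}-C\sqrt\tau.
\ee

Fix a continuous function $\varphi$ on $[-1,0]$ such that $\varphi(0)=0$, $\varphi=1$ on $[-3/8,-1/8]$, and $\varphi(-1-x)=-\varphi(x)$ for all $x$. For $K>0$, let $\psi_K=K\sqrt\tau\,\varphi(\cdot/\tau)$. Then $J\psi_K=\psi_K$. By \eqref{eq:pi} and the support theorem for the Brownian bridge, the event $\{\norm{Y_0-\psi_K}\leq\sqrt\tau\}$ has probability at least some $p_K>0$, uniformly in large $\tau$.

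Let $\mathcal A$ be its intersection with the event of Lemma \ref{lem:spread} for $\ell=\tau/8$. Then $P(\mathcal A)\geq p_K/2$. On $\mathcal A$ we have $\norm{JY_0-Y_0}\leq2\sqrt\tau$. Also, by Lemma \ref{lem:spread} and \eqref{eq:atT},
\be\label{eq:high}
\min Y_T-vT\geq(K-C)\sqrt\tau\quad\text{on }\mathcal A,
\ee
where $C$ does not depend on $K$. For a large fixed $K$, \eqref{eq:sum} gives $\M(T)+\widehat\M\geq\sqrt\tau$ on $\mathcal A$. Consequently,
$$4DT\geq E\big[(\M(T)+\widehat\M)^2\big]\geq p_K\tau/2.$$
Thus $D\geq c\tau^{-3/2}$. \qed

\subsection{Proof of Theorem \ref{thm:variance}}\label{sec:variance}

Recall that $Y(0)=0$, and let $N_*$ and $T$ be as in Section \ref{sec:D}.

Suppose first that $n_0\leq n\leq N_*$, so that $n\tau^{-1/2}\leq n^{2/3}$. Let $\ell=(R_1^2n)^{2/3}\leq\tau/8$. By Lemma \ref{lem:short}, $\norm{\tY(t_n)}_2\leq C\sqrt\ell$. This gives the upper bound, and also $|E[\tY(t_n)]|\leq C\sqrt\ell$.

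By \eqref{eq:pi}, the process $x\mapsto\ell^{-1/2}\tY(-\ell x)$ is a Brownian bridge of length $\tau/\ell\geq8$ plus an independent linear function. The slope of that function is bounded in $L^1$. On $[0,3]$, the law of the bridge has density at least $e^{-\omega(3)^2/10}$ with respect to Wiener measure, where $\omega$ denotes the path. So, for each $K$, the event that $\tY\geq K\sqrt\ell$ on $[-3\ell,-\ell]$ has probability bounded below uniformly in $\ell$ and $\tau$. Take $K$ large and apply Lemma \ref{lem:spread}, in which $N=n$. We obtain
$$P\big(\tY(t_n)-E[\tY(t_n)]\geq\sqrt\ell\big)\geq c.$$
Hence $\Var Y(t_n)\geq cn^{2/3}$.

Now suppose that $n\geq N_*$, so that $n^{2/3}+\tau\leq Cn\tau^{-1/2}$. The upper bound follows from \eqref{eq:approx} and Theorem \ref{thm:D}. By the Markov property, \eqref{eq:Gamma} and \eqref{eq:high} with $K$ large,
$$E[Y(t_n)\mid Y_T]-vt_n=\Gamma_{t_n-T}(Y_T)-vT\geq\sqrt\tau\quad\text{on }\mathcal A.$$
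Hence $\Var Y(t_n)\geq c\tau$. By \eqref{eq:approx},
$$Dt_n\leq2\Var Y(t_n)+C\tau\leq C\Var Y(t_n),$$
and $Dt_n\geq cn\tau^{-1/2}$ by Theorem \ref{thm:D}. \qed

\subsection{Proof of Theorem \ref{thm:width}}\label{sec:width}

Let $\lambda=\min((t/\tau)^{2/3},\tau)$ and $\ell=\lambda/16$. Let $R\geq1$ be a constant to be chosen, and set $N=\lfloor R^{-2}\ell^{3/2}\rfloor$ and $\delta=R\sqrt\ell$. We choose $n_0$ and $\tau_0$ after $R$, so that $\ell$ is as large as needed. Until $R$ is fixed, the constants do not depend on it.

Fix $s\in[t-\tau,t]$. Since $t_N\leq t/32$, we have $x_0=s-t_N\geq0$. Write $a=a_\tau$ and $S=S(a,x_0,\ell,N)$, and let $y$ be the solution on $S$ obtained from $Y^0$. The center of the top level of $S$ corresponds to time $s$.

\subsubsection*{Upper bound}
Suppose $\lambda\leq\tau/16$. Write $s=x_0'+t_k$ with $x_0'\in[-\tau/2,\tau/2+\chi_\tau)$. Then $N\leq k\leq(2\lambda)^{3/2}$, and Lemma \ref{lem:short}, applied at scale $2\lambda$, bounds $\sup_S|y-\mu_a|$ in $L^2$ by $C\sqrt\lambda$. In particular, $\norm{\tY^0(s)}_2\leq C\sqrt\lambda$ for each $s\in[t-\tau,t]$.

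Suppose instead that $\lambda>\tau/16$. By \eqref{eq:contraction}, Proposition \ref{prop:stationary} and Lemma \ref{lem:global}, the oscillation of $\tY^0$ on any time interval of length at most $\tau^{5/2}$ has $L^2$ norm at most $C\sqrt\tau\leq C\sqrt\lambda$.

Since $|a_\tau|\tau\leq C$, in both cases we obtain $E[\W(t)^2]\leq C\lambda$, and also
\be\label{eq:oscS}
E[\osc_S(y-\mu_a)]\leq C\sqrt\ell.
\ee

\subsubsection*{Lower bound}
By Lemma \ref{lem:curvature}, there is a slope $b>a$ with
$$\chi(b)N=\chi_\tau N-2\ell,\qquad|b|\leq C_2R^2\ell^{-1/2},$$
where $C_2\geq1$ is a constant. The strip $S'=S(b,x_0+2\ell,\ell,N)$ has base $[x_0+\ell,x_0+3\ell]$. Its core has the same top level as the core of $S$. On level $n$, the noise used by the two strips lies in $x_0+\chi_\tau n+[-\ell,3\ell]$. These intervals correspond to disjoint time intervals, so the noise extends to independent Brownian motions on a common quadrant $Q_l$, with $l$ far to the left.

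Let $g^a$ and $g^b$ be stationary solutions on $Q_l$ for this noise. We build them from the same Brownian motion on level $0$, so that $(g^b-g^a)(0,\cdot)$ is increasing. Since $d\nu_b/d\nu_a$ is decreasing, we may couple their left boundaries so that $\nabla g^b(n,l)\leq\nabla g^a(n,l)$ for all $n$.

Let $\mathcal G$ be the event that $S$ and $S'$ are good and that
$$\osc_S(y-\mu_a)\leq\delta,\qquad\osc_S(g^a-\mu_a)\leq\delta,\qquad\osc_{S'}(g^b-\mu_b)\leq\delta.$$
By \eqref{eq:oscS} and Lemmas \ref{lem:box} and \ref{lem:local}, $P(\mathcal G^c)\leq C/R$. Fix $R$ so that $P(\mathcal G^c)\leq0.05$.

Let $e=(y-g^a)(0,\cdot)$ on $[x_0-\ell,x_0+\ell]$, and extend $e$ continuously by constants on both sides. Let $u$ and $\hat u$ be the solutions on $Q_l$ whose boundary values are $g^a(n,r)+e(r)$ and $g^b(n,r)+e(r)$. By Lemma \ref{lem:increments}, $(\hat u-u)(N,\cdot)$ is nondecreasing.

On $\mathcal G$ we have $|e-e(x_0)|\leq2\delta$. By Lemma \ref{lem:compare}, both $u-g^a$ and $\hat u-g^b$ are within $2\delta$ of $e(x_0)$. Thus $u$ and $y$ agree on the base of $S$, and on $S$ they are within $3\delta$ of $\mu_a$ plus a common constant. The same is true of $\hat u$ and $g^b+e(x_0+\ell)$, with $S'$ and $\mu_b$ in place of $S$ and $\mu_a$. By Lemma \ref{lem:local}(c), on the common top level of the cores,
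$$|y-u|\leq c_\kappa,\qquad|\hat u-g^b-e(x_0+\ell)|\leq c_\kappa.$$

Let $d=\ell/(2C_2R^2)^2\leq\ell/4$ and $r=x_0+\chi_\tau N$. The last display and the monotonicity of $(\hat u-u)(N,\cdot)$ give
$$Y^0(s+d)-Y^0(s)\leq g^b(N,r+d)-g^b(N,r)+4c_\kappa\quad\text{on }\mathcal G.$$
By Lemma \ref{lem:shift}, the increment of $g^b$ is Gaussian with variance $d$ and mean $bd\leq\sqrt d/2$. It is therefore at most $-\sqrt d/2$ with probability at least $0.15$. If $\ell$ is large, then $4c_\kappa\leq\sqrt d/4$, and so
$$P\big(Y^0(s+d)-Y^0(s)\leq-\sqrt d/4\big)\geq0.1.$$
This holds for every $s\in[t-\tau,t]$, and $d$ does not depend on $s$. Finally,
$$4\tau\,\W(t)^2\geq\int_{t-\tau}^{t-d}\big(Y^0(s+d)-Y^0(s)\big)^2ds.$$
Taking expectations yields $E[\W(t)^2]\geq cd\geq c\lambda$. \qed

\end{document}
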